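\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cG{{\cal G}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{ques}{Question}

\title{Homology of $C^{1+\alpha}$-diffeomorphisms of the line\\ for small $\alpha$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize\noindent{\bf Abstract:} {\it
Tsuboi proved that the group of compactly supported $C^1$-diffeomorphisms of the line is acyclic. The Godbillon--Vey class shows that this fails in class $C^{1+\alpha}$ for $\alpha>1/2$.

We show that it also fails for arbitrarily small exponents. If $d\geq 3$ and $\frac1{d+1}<\alpha<\frac1d$, the homology of $\Diff_c^{1+\alpha}(\RR)$ in degree $d+1$ surjects onto $\RR$. Hence the classifying space for codimension one foliations of class $C^{1+\alpha}$ is not contractible for these exponents.

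The new characteristic classes are given by explicit integrals. They distinguish two ways of getting rid of commuting diffeomorphisms: conjugating them towards the identity, and repeating them infinitely often along contractions.}}

\section{Introduction}

\subsection{Acyclicity and regularity}

We study the homology of the group $\Diff^r_c(\RR)$ of compactly supported $C^r$-diffeomorphisms of the line, with the discrete topology. For $0<\alpha<1$, class $C^{1+\alpha}$ means that the derivative is $\alpha$-H\"older. A group is \textbf{\emph{acyclic}} if its integral homology vanishes in all positive degrees.

This homology governs codimension one foliations. Let $B\overline\Gamma{}^r_1$ be Haefliger's classifying space for transversely oriented codimension one foliations of class $C^r$. By a theorem of Mather \cite{Ma2} (see also \cite{Se}, and \cite{Ts3} for its use in low regularity), $\Diff_c^r(\RR)$ has the same integral homology as the loop space of $B\overline\Gamma{}^r_1$. The outcome depends on $r$.
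\begin{itemize}
\item The group is acyclic for $r=0$ (Mather \cite{Ma1}) and for $r=1$ (Tsuboi \cite{Ts1}).
\item For $r\geq2$, the Godbillon--Vey class maps $H_2$ onto $\RR$ (Thurston \cite{Th}).
\item This class extends to $r=1+\alpha$ when $\alpha>1/2$ (Hurder and Katok \cite{HK}; see also \cite{Ts2}).
\end{itemize}
Below the exponent $1/2$ the Godbillon--Vey integral is no longer defined. Tsuboi \cite{Ts3} adapted his method to H\"older classes, where it gives vanishing in a range of low degrees depending on $\alpha$. To our knowledge, no nonzero homology class was known for any $\alpha<1/2$. This left the following question open.

\begin{ques}\label{q.main}
Is $\Diff_c^{1+\alpha}(\RR)$ acyclic for all $\alpha<1/2$, or at least for all sufficiently small $\alpha>0$?
\end{ques}

\subsection{Statement of the results}

Both parts of Question~\ref{q.main} have a negative answer.

\begin{theo}\label{t.main}
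Let $d\geq3$ be an integer and $\frac1{d+1}<\alpha<\frac1d$. Then there is a surjective homomorphism
$$H_{d+1}\big(\Diff_c^{1+\alpha}(\RR);\ZZ\big)\longrightarrow\RR .$$
\end{theo}

Mather's theorem, which we use nowhere else, then gives:

\begin{coro}
If $0<\alpha<1/3$ and $1/\alpha$ is not an integer, then $B\overline\Gamma{}_1^{1+\alpha}$ is not contractible.
\end{coro}

The homomorphism of Theorem~\ref{t.main} comes from a cocycle on the diffeomorphisms of the circle $S^1=\RR/\ZZ$. We write $G^\alpha=\Diff_+^{1+\alpha}(S^1)$. For an open arc $J$, we write $G^\alpha(J)$ for the subgroup of elements with compact support in $J$. It is isomorphic to $\Diff_c^{1+\alpha}(\RR)$, so Theorem~\ref{t.main} is contained in the next statement.

\begin{theo}\label{t.cocycle}
Let $d\geq3$. There is an infinite dimensional vector space $E$ of real $(d+1)$-cocycles on $\bigcup_{\alpha>1/(d+1)}G^\alpha$ with the following properties.
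\begin{enumerate}
\item If $\beta>\frac1d$, every $c\in E$ is a coboundary on $G^\beta$.
\item If $\frac1{d+1}<\alpha<\frac1d$ and $J$ is an open arc, every nonzero $c\in E$ takes all real values on the integral cycles of $G^\alpha(J)$.
\end{enumerate}
\end{theo}

Thus the homology changes each time the exponent crosses one of the values $\frac13,\frac14,\dots$:

\begin{coro}
If $d\geq 3$ and $\frac1{d+1}<\alpha<\frac1d<\beta<1$, the inclusion of $\Diff_c^{1+\beta}(\RR)$ in $\Diff_c^{1+\alpha}(\RR)$ is not surjective on $H_{d+1}$. The same holds on the circle.
\end{coro}

The thresholds $1/d$ also occur in the generalized Kopell lemma \cite{DKN} and in the critical regularity of nilpotent groups \cite{EK}. Our proof does not use these results.

\subsection{Two ways of filling a torus}

Our two fillings resemble two operations in the work of Bonatti and Farinelli \cite{BF,Fa}. For a group of $C^1$-diffeomorphisms of a segment, they show that two properties are equivalent. The first is that a path of conjugacies leads the group to the identity. The second is that the group embeds in the centralizer of a contraction, that is, it can be repeated in all the successive fundamental domains. They also obtain large groups by placing infinitely many actions, closer and closer to the identity, on disjoint segments.

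We compare two similar operations in class $C^{1+\alpha}$. A family of $d$ commuting diffeomorphisms defines a $d$-cycle $T$, a torus. For suitable smooth families, each operation shows that $T$ is a boundary.
\begin{itemize}
\item \emph{By conjugacy.} The conjugacies leading the family to the identity give a smooth chain $V$ with $\partial V=T$ (Section~\ref{s.conjugacy}).
\item \emph{By repetition.} If $d\alpha<1$, copies of the family that tend to the identity can be repeated along finitely many contractions. This gives a chain $W$ with $\partial W=T$, whose size is controlled by the $C^{1+\alpha}$-size of the family (Section~\ref{s.repetition}).
\end{itemize}
In Section~\ref{s.cocycle} we build a $(d+1)$-cocycle $c$, defined for $(d+1)\alpha>1$. On smooth diffeomorphisms it solves the cohomological equation $c=\delta b$, so $c(V)=b(T)$. We exhibit families of bounded $C^{1+\alpha}$-size for which $b(T)$ is unbounded. Since $c(W)$ stays bounded, the cycle $V-W$ is not a boundary.

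Some ingredients come from elsewhere. Killing homology by infinite repetition is due to Mather \cite{Ma1}, and combining it with subdivision to gain regularity is Tsuboi's method \cite{Ts1,Ts3}. Section~\ref{s.repetition} is a self-contained version of that method for tori. One factor of $c$ is an analogue, for $(d+1)$-tuples of points, of the Liouville cocycle used by Navas \cite{Na}. The idea of compensating low regularity by a high degree is familiar from Connes' cyclic cocycles \cite{Co}.

\subsection{Remaining exponents}

Our method says nothing when $\alpha\in[\frac13,\frac12]$ or $1/\alpha\in\ZZ$. The interval $(\frac13,\frac12)$ corresponds to $d=2$, and Remark~\ref{r.two} explains why the construction fails there.

\begin{ques}
Is $\Diff_c^{1+\alpha}(\RR)$ acyclic for $\frac13<\alpha<\frac12$? What happens at the exponents $1/d$?
\end{ques}

\section{Background}

\subsection{H\"older norms}

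For $g\in G^\alpha$, let $\|g\|$ be the $\alpha$-H\"older constant of $\log Dg$. This function vanishes somewhere, so $|\log Dg|\leq\|g\|$. A subset of $G^\alpha$ is \textbf{\emph{bounded}} if $\|\cdot\|$ is bounded on it. Products and inverses of bounded sets are bounded.

We identify the arc $(0,\frac12)$ with an interval of $\RR$. For diffeomorphisms supported in this arc, conjugacy by an affine map of ratio $r$ multiplies the norm by $r^{-\alpha}$.

\begin{lemm}\label{l.glue}
Let $I_n\subset(0,\frac12)$ be pairwise disjoint segments, and let $g_n\in G^\alpha$ be supported in $I_n$ with $\|g_n\|\leq a$. Let $g$ be equal to $g_n$ on each $I_n$ and to the identity elsewhere. Then $g\in G^\alpha$ and $\|g\|\leq2a$.
\end{lemm}

\begin{proof}
Let $u$ be equal to $\log Dg_n$ on $I_n$ and to $0$ elsewhere. It vanishes at the end points of every $I_n$, so it is $\alpha$-H\"older with constant at most $2a$. Since $\int_{I_n}e^u=|I_n|$, the map $g$ is a primitive of $e^u$.
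\end{proof}

\subsection{Chains and tori}

An $n$-chain of a group $\Gamma$ is a finite integral combination of tuples $(g_0,\dots,g_n)$, taken up to simultaneous right multiplication. The boundary is the usual alternating sum. Commuting elements $g_1,\dots,g_j$ define the cycle
$$T(g_1,\dots,g_j)=\sum_{\pi\in S_j}\sgn(\pi)\,\big(id,\ g_{\pi(1)},\ g_{\pi(2)}g_{\pi(1)},\ \dots,\ g_{\pi(j)}\cdots g_{\pi(1)}\big).$$
We call it a \textbf{\emph{torus}}, and write $\langle g_1,\dots,g_j\rangle\in H_j(\Gamma;\ZZ)$ for its class. This class is the Pontryagin product of the $g_i$, and it has the following standard properties \cite[Chapters II and V]{Br}.
\begin{itemize}
\item[(T1)] It is invariant under simultaneous conjugacy in $\Gamma$.
\item[(T2)] For elements of a given abelian subgroup, it is alternating and additive in each variable.
\item[(T3)] Suppose that $g_1,\dots,g_i$ lie in a subgroup $\Gamma'$, that their class vanishes in $H_i(\Gamma')$, and that $g_{i+1},\dots,g_j$ commute with all of $\Gamma'$. Then $\langle g_1,\dots,g_j\rangle=0$.
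\end{itemize}
Property (T3) holds because the class is the image of a cross product whose first factor is zero.

\section{The cocycles}\label{s.cocycle}

In this section we define $b$ and $c$, and compute $b$ on some tori. The integer $d\geq3$ is fixed from now on.

\subsection{Densities on configurations of points}

The \textbf{\emph{shape}} of an increasing tuple $x=(x_0<\dots<x_d)$ of real numbers is
$$\sigma(x)=\Big(\frac{x_1-x_0}{x_d-x_0},\dots,\frac{x_{d-1}-x_0}{x_d-x_0}\Big).$$
A \textbf{\emph{weight}} is a smooth real function $\theta$ with compact support in the open simplex of all shapes. Given a weight, put
$$\Lambda(x)=\frac{\theta(\sigma(x))}{(x_d-x_0)^{d+1}}$$
if $x$ is increasing, and $\Lambda(x)=0$ otherwise. The function $\Lambda$ is smooth on $\RR^{d+1}$ minus the diagonal line. It is invariant under translations and positively homogeneous of degree $-(d+1)$. There is $\gamma\in(0,1)$ such that
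\begin{equation}\label{e.gaps}
|x_i-x_j|\geq\gamma\diam(x)\quad\text{for all } i\neq j\text{ and all $x$ in the support of }\Lambda .
\end{equation}

We transfer $\Lambda$ to the circle. Fix a smooth function $\chi$ equal to $1$ on $[0,\frac18]$ and to $0$ on $[\frac15,\infty)$. If $x\in(S^1)^{d+1}$ has a lift $\tilde x$ of diameter less than $\frac14$, put $\lambda(x)=\chi(\diam\tilde x)\Lambda(\tilde x)$. Otherwise put $\lambda(x)=0$. For $g\in G^\alpha$ and $1\leq i\leq d$, define
$$\lambda_g(x)=\lambda\big(g(x_0),\dots,g(x_d)\big)\prod_{k=0}^dDg(x_k),\qquad A^i_g(x)=\log Dg(x_i)-\log Dg(x_0).$$

\begin{lemm}\label{l.decay}
For every bounded subset of $G^\alpha$ there is $C$ such that, for $g$ in this set and $L=\diam(x)>0$,
$$|A^i_g(x)|\leq CL^\alpha,\qquad|\lambda_g(x)|\leq CL^{-d-1},\qquad|\lambda_g(x)-\lambda(x)|\leq CL^{\alpha-d-1}.$$
\end{lemm}

\begin{proof}
The first estimate is the H\"older condition. The second holds because $g$ is uniformly bi-Lipschitz. The second implies the third when $L$ is bounded away from $0$.

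We may therefore assume that $L$ is so small that $\lambda=\Lambda$ at $x$ and at its image. Put
$$y_k=x_0+\frac{g(x_k)-g(x_0)}{Dg(x_0)}=x_k+O(L^{1+\alpha}).$$
By invariance and homogeneity,
$$\lambda_g(x)=\Lambda(y)\prod_{k=0}^d\frac{Dg(x_k)}{Dg(x_0)}=\Lambda(y)\big(1+O(L^\alpha)\big).$$
The gradient of $\Lambda$ is $O(L^{-d-2})$ between $x$ and $y$. Hence $\Lambda(y)-\Lambda(x)=O(L^{\alpha-d-1})$.
\end{proof}

\subsection{The cochains $b$ and $c$}

We set, with integrals over $(S^1)^{d+1}$,
\begin{align*}
b(g_0,\dots,g_d)&=\int\lambda_{g_0}\prod_{i=1}^d\big(A^i_{g_i}-A^i_{g_{i-1}}\big)\,dx,\\
c(g_0,\dots,g_{d+1})&=\int\big(\lambda_{g_1}-\lambda_{g_0}\big)\prod_{i=1}^d\big(A^i_{g_{i+1}}-A^i_{g_i}\big)\,dx.
\end{align*}
Both expressions depend linearly on $\theta$.

\begin{prop}\label{p.cocycle}
\begin{enumerate}
\item If $(d+1)\alpha>1$, then $c$ is a cocycle on $G^\alpha$. When its arguments range over a bounded set, $c$ is bounded and continuous for the $C^1$-topology.
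\item If $d\alpha>1$, then $b$ is a cochain on $G^\alpha$ and $c=\delta b$.
\end{enumerate}
\end{prop}

\begin{proof}
The tuples of diameter at most $L$ form a set of measure $O(L^d)$. By Lemma~\ref{l.decay}, the tuples of diameter between $2^{-k-1}$ and $2^{-k}$ contribute
$$O\big(2^{-k((d+1)\alpha-1)}\big)\ \text{ to }c,\qquad O\big(2^{-k(d\alpha-1)}\big)\ \text{ to }b.$$
This gives absolute convergence and boundedness. Continuity follows by dominated convergence.

Let $h$ act diagonally on tuples. Then $A^i_{gh}=A^i_g\circ h+A^i_h$, and $\lambda_{gh}\,dx$ is the pull-back of $\lambda_g\,dx$ by $h$. A change of variables shows that $b$ and $c$ are invariant under right multiplication.

Finally, fix $x$. The function $P(g_0,\dots,g_d)=\prod_i(A^i_{g_i}-A^i_{g_{i-1}})(x)$ is a cup product of coboundaries, so $\delta P=0$. Therefore
$$\delta(\lambda_{g_0}P)(g_0,\dots,g_{d+1})=(\lambda_{g_1}-\lambda_{g_0})\,P(g_1,\dots,g_{d+1}).$$
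Thus the integrand of $c$ is, at each point, the coboundary of the integrand of $b$. This gives $\delta c=0$ whenever $c$ converges, and $c=\delta b$ whenever $b$ converges.
\end{proof}

\subsection{The value of $b$ on a torus}

Let $p\in\RR^d$ have coordinates that are not all equal. For $y\in\RR$ and a permutation $\pi$ of $\{0,\dots,d\}$, let $x^\pi(y,p)$ be the tuple with $y$ in position $\pi(0)$ and $p_j$ in position $\pi(j)$. The \textbf{\emph{kernel}} of the weight $\theta$ is
$$K(p)=\sum_\pi\sgn(\pi)\int_\RR\Lambda\big(x^\pi(y,p)\big)\,dy .$$
It is smooth, invariant under translations and positively homogeneous of degree $-d$. By (\ref{e.gaps}),
\begin{equation}\label{e.kernel}
|K(p)|\leq C\diam(p)^{-d},\qquad |p_i-p_j|\geq\gamma\diam(p)\ \text{ for $i\ne j$ on the support of }K.
\end{equation}
Put $\eta=\gamma/10$.

\begin{lemm}\label{l.torus}
Let $g_1,\dots,g_d$ be smooth diffeomorphisms with pairwise disjoint compact supports in $(0,\eta)$. Then
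$$b\big(T(g_1,\dots,g_d)\big)=\int K(p)\prod_{j=1}^d\log Dg_j(p_j)\,dp .$$
\end{lemm}

\begin{proof}
Put $v_j=\log Dg_j$. As the supports are disjoint, the logarithm of the derivative of a product of distinct $g_j$ is the sum of the corresponding $v_j$. The definitions of $T$ and $b$ then give
$$b(T)=\int\lambda(x)\det\big(v_j(x_i)-v_j(x_0)\big)_{1\leq i,j\leq d}\,dx .$$
This determinant equals that of the matrix with rows $(1,v_1(x_i),\dots,v_d(x_i))$, $0\leq i\leq d$. So it is equal to $\sum_\pi\sgn(\pi)\prod_jv_j(x_{\pi(j)})$.

Each term of this sum vanishes near the diagonal, and can be integrated separately. If $d$ of the points lie in $(0,\eta)$, then (\ref{e.gaps}) shows that only tuples of diameter at most $\frac1{10}$ contribute. For those, $\lambda=\Lambda$. Setting $y=x_{\pi(0)}$ and $p_j=x_{\pi(j)}$ gives the formula.
\end{proof}

The hypothesis $d\geq3$ enters through the next two lemmas.

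\begin{lemm}\label{l.rank}
The linear map $\theta\mapsto K$ has infinite rank.
\end{lemm}

\begin{proof}
Consider $x^*=(\frac12,1,2,\dots,d)$. Deleting the first entry leaves an arithmetic progression. Deleting any other entry does not: the first gap is then a half-integer and the second is an integer.

Hence there are neighborhoods $U$ of $\sigma(x^*)$ and $U'$ of $(1,\dots,d)$ with the following property. If $\theta$ is supported in $U$ and $p\in U'$, only the identity permutation contributes to $K(p)$, that is,
$$K(p)=\int_{y<p_1}\Lambda(y,p_1,\dots,p_d)\,dy .$$

Given $k$, choose $p^1,\dots,p^k\in U'$ with $\sigma(\frac12,p^n)\in U$, no two of which are related by an affine map. Let $\theta_n\geq0$ be positive at $\sigma(\frac12,p^n)$ and have very small support. Its kernel is positive at $p^n$ and vanishes at $p^m$ for $m\neq n$. These $k$ kernels are linearly independent.
\end{proof}

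\begin{lemm}\label{l.mixed}
If $K$ is not identically zero, there is $p^*\in(0,1)^d$, with distinct coordinates, such that $\partial_1\cdots\partial_dK(p^*)\neq0$.
\end{lemm}

\begin{proof}
Fix distinct values for $d-1\geq2$ of the coordinates. By (\ref{e.kernel}), $K$ and all its derivatives have compact support in the remaining coordinate. So if $F$ is $K$ or one of its partial derivatives, $\partial_jF\equiv0$ implies $F\equiv0$.

Applying this $d$ times shows that $\partial_1\cdots\partial_dK$ is nonzero at some point. The coordinates of that point are distinct by (\ref{e.kernel}), and an affine map brings it into $(0,1)^d$.
\end{proof}

\begin{rema}\label{r.two}
For $d=2$ the kernel always vanishes. The three possible positions of $y$ give
$$K(0,1)=\int\theta(\sigma)\big((1-\sigma)-1+\sigma\big)\,d\sigma=0 .$$
\end{rema}

\section{Filling by infinite repetition}\label{s.repetition}

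We need fillings that are uniform in an integer parameter $N$ and continuous in a real parameter $t$. To get both at once, we work in a group of families.

For an open arc $J\subset(0,\frac12)$, let $\cG(J)$ be the set of families $g=(g_{N,t})_{N\geq1,\,t\in[0,1]}$ of elements of $G^\alpha(J)$ such that:
\begin{itemize}
\item all the supports lie in one compact subset of $J$;
\item $\|g\|=\sup_{N,t}\|g_{N,t}\|$ is finite;
\item for each $N$, the path $t\mapsto g_{N,t}$ is continuous for the $C^1$-topology.
\end{itemize}
This is a group under termwise composition. It contains $G^\alpha(J)$ as the subgroup of constant families.

\begin{defi}
A \textbf{\emph{tame flow of rank $j$}} in $J$ is a homomorphism $\varphi\colon\RR^j\to\cG(J)$ such that all the $\varphi(s)$ are supported in one segment of $J$, and $\|\varphi(s)\|\leq C|s|$ for some $C$ and all $|s|\leq1$. We write $\langle\varphi\rangle=\langle\varphi(e_1),\dots,\varphi(e_j)\rangle$, where $e_1,\dots,e_j$ is the canonical basis.
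\end{defi}

\begin{prop}\label{p.repetition}
Let $j\geq1$ and $j\alpha<1$. For every tame flow $\varphi$ of rank $j$ in $J$, one has $\langle\varphi\rangle=0$ in $H_j(\cG(J);\ZZ)$.
\end{prop}

\begin{proof}
We argue by induction on $j$, for all arcs at once. Let $I_0$ be a segment supporting $\varphi$, and let $I\subset J$ be a segment containing $I_0$ in its interior.

\medskip\noindent\emph{The contractions.} For an integer $q\geq 2$, put $M=q^j$ and $r=q^{-1/\alpha}$. Since $j\alpha<1$, the product $Mr$ tends to $0$ as $q\to\infty$. So for large $q$ there are increasing affine maps $\tau_1,\dots,\tau_M$ of ratio $r$ such that
$$I_0,\quad I_1=\tau_1(I),\quad\dots,\quad I_M=\tau_M(I)$$
are pairwise disjoint subsegments of $I$. Extend each $\tau_i|_I$ to a smooth element of $G^\alpha(J)$. The segments $w(I_0)$, where $w$ runs over the positive words in the $\tau_i$ (including the empty word), are pairwise disjoint.

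\medskip\noindent\emph{The repeated flow.} For a word $w$ of length $k$, put
$$\varphi_w(s)=w\,\varphi(q^{-k}s)\,w^{-1}.$$
Let $\Phi(s)$ be equal to $\varphi_w(s)$ on each $w(I_0)$ and to the identity elsewhere. For $|s|\leq1$,
$$\|\varphi_w(s)\|\leq r^{-k\alpha}\,Cq^{-k}|s|=C|s|,$$
so $\|\Phi(s)\|\leq2C|s|$ by Lemma~\ref{l.glue}. Moreover $|\log D\varphi_w(s)|\leq Cq^{-k}$. Hence $\Phi(s)$ is a uniform $C^1$-limit of finite products, and depends continuously on $t$. Since $\Phi(s+s')=\Phi(s)\Phi(s')$, it follows that $\Phi$ is a tame flow supported in $I$.

By construction,
$$\Phi(s)=\psi_0(s)\psi_1(s)\cdots\psi_M(s),\qquad\psi_0=\varphi,\quad\psi_i(s)=\tau_i\,\Phi(s/q)\,\tau_i^{-1}\ \ (i\geq1).$$
Each $\psi_i$ is a tame flow supported in $I_i$, so together they generate an abelian group. By (T2),
\begin{equation}\label{e.expand}
\langle\Phi\rangle=\sum_{0\leq i_1,\dots,i_j\leq M}\langle\psi_{i_1}(e_1),\dots,\psi_{i_j}(e_j)\rangle .
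\end{equation}

\medskip\noindent\emph{The mixed terms vanish.} Suppose that an index $i$ occurs exactly $m$ times in a term, with $1\leq m<j$. This cannot happen when $j=1$. Let $J'\subset J$ be an open arc containing $I_i$ and disjoint from the other segments among $I_0,\dots,I_M$.

The $m$ entries with index $i$ come from the restriction of $\psi_i$ to a coordinate subspace. This restriction is a tame flow of rank $m$ in $J'$, so by induction their class vanishes in $H_m(\cG(J'))$. The other entries commute with $\cG(J')$. By (T2) and (T3), the term is zero.

\medskip\noindent\emph{Conclusion.} Only the terms with $i_1=\dots=i_j$ remain in (\ref{e.expand}). Using (T1), then (T2) and $M=q^j$, we get
$$\langle\Phi\rangle=\langle\varphi\rangle+M\,\langle\Phi(e_1/q),\dots,\Phi(e_j/q)\rangle=\langle\varphi\rangle+\langle\Phi\rangle .$$
Hence $\langle\varphi\rangle=0$.
\end{proof}

\section{Filling by conjugacy}\label{s.conjugacy}

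In this section $\theta$ is a weight with $K\not\equiv0$. We build smooth tori that bound smooth chains and on which $b$ is large.

\subsection{Flows that can be conjugated to the identity}

The following lemma is the classical flattening of the affine group at the ends of a segment (see \cite{Ts0}).

\begin{lemm}\label{l.affine}
For every segment $I\subset\RR$ there is a smooth vector field $X$, positive inside $I$ and zero elsewhere, whose flow $(f^s)$ has the following property. For every $\mu>0$ there is a smooth diffeomorphism $h_\mu$ supported in $I$ with $h_\mu f^sh_\mu^{-1}=f^{\mu s}$ for all $s$.
\end{lemm}

\begin{proof}
Assume $I=[0,1]$. Take an increasing diffeomorphism $\zeta\colon(0,1)\to\RR$ equal to $-\exp(e^{1/x})$ near $0$ and to $\exp(e^{1/(1-x)})$ near $1$. Near $0$,
$$\zeta\,\partial_\zeta=-x^2e^{-1/x}\,\partial_x,\qquad\partial_\zeta=x^2e^{-1/x}\exp(-e^{1/x})\,\partial_x,$$
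and similar formulas hold near $1$. So both fields extend by zero to smooth fields on $\RR$. Take $X=\partial_\zeta$, and let $h_\mu$ be the map $\zeta\mapsto\mu\zeta$.
\end{proof}

As $\mu\to0$, the conjugates by $h_\mu$ tend to the identity. Thus these flows are $C^1$-close to the identity in the sense of \cite{BF}.

Let $p^*$ be given by Lemma~\ref{l.mixed}. Choose pairwise disjoint segments $I_j\subset(0,1)$ around the points $p_j^*$, so small that $\partial_1\cdots\partial_dK$ does not vanish on their product. Let $X_j$ and $(f_j^s)$ be given by Lemma~\ref{l.affine} on $I_j$. Integration by parts gives
\begin{equation}\label{e.kappa}
\kappa:=\int K(p)\prod_jDX_j(p_j)\,dp=(-1)^d\int\partial_1\cdots\partial_dK(p)\prod_jX_j(p_j)\,dp\neq0 .
\end{equation}

We now repeat this pattern $N$ times. Let $R\geq2$ be a constant, to be fixed below. Put
$$\ell_N=\frac\eta{NR},\qquad a_n(x)=\ell_N(x+nR)\quad(0\leq n<N),\qquad f_{j,N}^s=\prod_{n=0}^{N-1}a_nf_j^sa_n^{-1}.$$
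For fixed $N$, the $d$ smooth flows $(f_{j,N}^s)$ have pairwise disjoint compact supports in $(0,\eta)$. We write
$$T_N^s=T(f_{1,N}^s,\dots,f_{d,N}^s).$$

\begin{lemm}\label{l.smoothfilling}
For all $N$ and $s$, the torus $T_N^s$ bounds a chain of smooth diffeomorphisms with compact support in $(0,\eta)$.
\end{lemm}

\begin{proof}
Put $g_j=f_{j,N}^s$. Let $h$ be the product of the $N$ copies $a_nh_2a_n^{-1}$, where $h_2$ is given by Lemma~\ref{l.affine} on $I_1$ with $\mu=2$. Then $hg_1h^{-1}=g_1^2$, and $h$ commutes with $g_2,\dots,g_d$. In the homology of $\Diff_c^\infty((0,\eta))$, properties (T1) and (T2) give
$$\langle g_1,\dots,g_d\rangle=\langle g_1^2,g_2,\dots,g_d\rangle=2\langle g_1,\dots,g_d\rangle .\qedhere$$
\end{proof}

\subsection{The size of $b$}

\begin{lemm}\label{l.large}
One can choose $R$ and $s_0>0$ so that $|b(T_N^s)|\geq\frac12|\kappa|\,Ns^d$ for all $N\geq1$ and $0\leq s\leq s_0$.
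\end{lemm}

\begin{proof}
Put $v_j^s=\log Df_j^s$. Then $v_j^s=s\,DX_j+O(s^2)$ uniformly. The measure $K(p)\,dp$ is invariant under increasing affine maps, so Lemma~\ref{l.torus} gives
$$b(T_N^s)=\sum_{n\in\{0,\dots,N-1\}^d}\ \int_{I_1\times\dots\times I_d}K(p+Rn)\prod_jv_j^s(p_j)\,dp .$$

Consider first the $N$ terms with $n_1=\dots=n_d$. By (\ref{e.kappa}), each of them equals $\kappa s^d+O(s^{d+1})$.

For $m\geq1$, there are at most $d^2N(m+1)^{d-2}$ indices $n$ with $\max n_j-\min n_j=m$. For these, $\diam(p+Rn)\geq Rm-1\geq Rm/2$. By (\ref{e.kernel}), all the remaining terms together are bounded in absolute value by
$$C\,Ns^d\sum_{m\geq1}\frac{(m+1)^{d-2}}{(Rm)^d}\leq\frac{C'}{R^d}\,Ns^d,$$
where $C'$ does not depend on $R$, $N$ or $s\in[0,1]$. It suffices to take $R$ large and $s_0$ small.
\end{proof}

\section{Comparison of the two fillings: proof of Theorem~\ref{t.cocycle}}

By Lemma~\ref{l.rank}, there is an infinite dimensional space of weights on which $\theta\mapsto K$ is injective. Let $E$ be the space of the corresponding cocycles $c$. Item~1 of the theorem follows from Proposition~\ref{p.cocycle}.

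Let $\theta$ be a nonzero weight in this space, and let $\frac1{d+1}<\alpha<\frac1d$. We show that $c$ takes all real values on the cycles of $G^\alpha(J)$. This proves item~2, and also shows that $\theta\mapsto c$ is injective, so that $E$ is infinite dimensional. Inner automorphisms of $G^\alpha$ act trivially on homology, so we may assume $J=(0,\frac12)$.

Fix $R$ as in Lemma~\ref{l.large}, and define
$$\varphi(s)_{N,t}=\prod_{j=1}^df_{j,N}^{\,t\,\ell_N^\alpha\,s_j},\qquad s=(s_1,\dots,s_d)\in\RR^d .$$
One has $\|f_j^u\|\leq C|u|$ for $|u|\leq1$, and conjugacy by $a_n$ multiplies norms by $\ell_N^{-\alpha}$. By Lemma~\ref{l.glue}, $\varphi$ is a tame flow of rank $d$ in $J$. Evaluating the torus $T(\varphi(e_1),\dots,\varphi(e_d))$ at $(N,t)$ gives the smooth torus
$$T_{N,t}=T_N^{\,t\,\ell_N^\alpha}.$$

\medskip\noindent\emph{The filling by repetition.} Since $d\alpha<1$, Proposition~\ref{p.repetition} provides a single $(d+1)$-chain $W$ of $\cG(J)$ whose evaluations satisfy $\partial W_{N,t}=T_{N,t}$ for all $(N,t)$. The chain $W$ involves only finitely many elements of $\cG(J)$, and $(d+1)\alpha>1$. By Proposition~\ref{p.cocycle}, there is a constant $B$ such that
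$$|c(W_{N,t})|\leq B\quad\text{for all }(N,t),$$
and $c(W_{N,t})$ is continuous in $t$.

\medskip\noindent\emph{The filling by conjugacy.} Lemma~\ref{l.smoothfilling} provides chains $V_{N,t}$ of smooth diffeomorphisms with $\partial V_{N,t}=T_{N,t}$. On smooth diffeomorphisms $c=\delta b$, so
$$c(V_{N,t})=b(T_{N,t}).$$
By Lemma~\ref{l.torus}, this number is continuous in $t$ and vanishes at $t=0$. By Lemma~\ref{l.large}, for large $N$,
$$|b(T_{N,1})|\geq\frac{|\kappa|}2\,N\ell_N^{d\alpha}=\frac{|\kappa|}2\Big(\frac\eta R\Big)^{d\alpha}N^{1-d\alpha},$$
which tends to infinity with $N$.

\medskip\noindent\emph{Conclusion.} Fix $N$ such that $|b(T_{N,1})|>2B$. The chains $Z_t=V_{N,t}-W_{N,t}$ are integral cycles of $G^\alpha(J)$. The function
$$t\longmapsto c(Z_t)=b(T_{N,t})-c(W_{N,t})$$
is continuous, and $|c(Z_0)|\leq B<|c(Z_1)|$. So the image of the homomorphism
$$c\colon H_{d+1}(G^\alpha(J);\ZZ)\longrightarrow\RR$$
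contains a nontrivial interval. Being a subgroup, it is all of $\RR$. This proves Theorem~\ref{t.cocycle}, and with it Theorem~\ref{t.main}.\hfill$\Box$

\end{document}
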